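\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Supp}{Supp}

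\title{Mordell--Weil Ranks of Abelian Varieties over Finite Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A basic problem about abelian varieties over complex function fields is how fast the Mordell--Weil rank can grow in extensions of degree $n$ with a fixed ramification locus. The classical geometric bound is linear in $n$. We show that the rank is $O(n^{1/v})$ when every simple factor of the abelian variety has at least $v$ moduli. No condition is placed on the Galois group or on the bad reduction. The proof combines the Hodge index theorem for Betti forms with the mixed Ax--Schanuel theorem. As a consequence, the rank stays finite in every finitely ramified $p$-adic Lie extension of small dimension. For non-isotrivial elliptic curves we obtain the bound $O(\sqrt n)$ modulo the points that come from curves. The problem over function fields of curves remains open.
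\end{abstract}

\maketitle

\section{Introduction}\label{section: introduction}

Let $U$ be a smooth connected quasi-projective variety over $\CC$, with function field $K$, and fix an algebraic closure $\Kbar$. A finite extension $F\subseteq\Kbar$ of $K$ is \textbf{unramified over $U$} if the normalization $U_F$ of $U$ in $F$ is \'etale over $U$. Let $A$ be an abelian variety of dimension $g$ over $K$. After shrinking $U$, it extends to an abelian scheme $\calA\to U$, and the groups $H_1(\calA_u,\RR)$ form a local system $\HH$.

Suppose for the moment that no factor of $A_{\Kbar}$ is defined over $\CC$. Then $A(F)$ is finitely generated by the Lang--N\'eron theorem, and $A(F)\otimes\RR$ embeds in $H^1(U_F,\HH)$. As $\pi_1(U_F)$ has $O([F:K])$ generators, one gets the \textbf{geometric bound}
\begin{equation}\label{eqn: geometric bound}
\rank A(F)\leq C\,[F:K].
\end{equation}
When $U$ is a curve, its precise form is the Grothendieck--Ogg--Shafarevich bound. Silverman \cite{Sil04} raised the problem of how far this bound can be improved in unramified covers. Over $\CC$, the first thing to decide is the following.

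\begin{ques}\label{ques: sublinear}
Is $\rank A(F)=o([F:K])$ as $F$ runs through the finite extensions of $K$ unramified over $U$?
\end{ques}

In characteristic $p$ the answer is negative, since Ulmer \cite{Ulm02} found an elliptic curve over $\overline{\FF}_p(t)$ whose rank grows linearly along a sequence of Kummer extensions. For curves over number fields, Silverman \cite{Sil04} improved \eqref{eqn: geometric bound} in abelian towers, assuming the Tate conjecture. Ellenberg \cite{Ell06} and Pacheco \cite{Pac06} proved unconditional bounds that also allow non-abelian covers. These improvements come from the Galois group of the constant field, so they disappear over $\CC$. The recent paper \cite{MW26} proves finite generation over unramified abelian extensions in characteristic zero, including Kummer towers over $\CC(t)$. We know of no published improvement of \eqref{eqn: geometric bound} over $\CC$ for arbitrary covers.

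For $P\in A(\Kbar)$, define the \textbf{number of moduli} $\mu(A,P)$ as the least transcendence degree over $\CC$ of an algebraically closed field $\CC\subseteq k\subseteq\Kbar$ over which the pair $(A_{\Kbar},P)$ can be defined. Put $\mu(A)=\mu(A,0)$. Let
\[
A_{<m}\subseteq A(\Kbar)
\]
be the subgroup generated by the torsion points and the points $P$ with $\mu(A,P)<m$. Our main theorem bounds the rank modulo this subgroup.

\begin{thm}\label{main thm}
Let $A$ be a geometrically simple abelian variety over $K$, and let $m\geq1$ be an integer. There is a constant $C$, depending only on $A$, $U$ and $m$, such that
\[
\rank\frac{A(F)}{A(F)\cap A_{<m}}\leq C\,[F:K]^{1/m}
\]
for every finite extension $F$ of $K$ unramified over $U$.
\end{thm}

When $m\leq\mu(A)$, the group $A_{<m}$ is just the torsion subgroup. This gives the following bound on the whole Mordell--Weil group.

\begin{thm}[{=Theorem~\ref{thm: many moduli}}]\label{main thm: many moduli}
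Let $A$ be an abelian variety over $K$ such that every simple factor of $A_{\Kbar}$ has at least $v\geq1$ moduli. Then $\rank A(F)=O([F:K]^{1/v})$ for the finite extensions $F$ unramified over $U$.
\end{thm}

So Question \ref{ques: sublinear} has a positive answer, with a power saving, whenever no factor of $A_{\Kbar}$ comes from the function field of a curve. For a factor that does come from a curve, we bound the contribution of all points that do not.

\begin{thm}[{=Theorem~\ref{thm: one modulus}}]\label{main thm: one modulus}
Let $A$ be geometrically simple with $\mu(A)=1$, for example an elliptic curve with non-constant $j$-invariant. Let $A_0$ be a model of $A_{\Kbar}$ over an algebraically closed field $K_0\subseteq\Kbar$ of transcendence degree one over $\CC$. Then
\[
\rank A(F)=\rank\bigl(A(F)\cap A_0(K_0)\bigr)+O\bigl([F:K]^{1/2}\bigr)
\]
for the finite extensions $F$ unramified over $U$.
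\end{thm}

Our method does not bound the first term on the right, and Question \ref{ques: sublinear} remains open when $\dim U=1$. We also do not know whether the exponents above are optimal.

Theorem \ref{main thm: many moduli} forces the rank to stop growing when the Galois groups have no small representations. The first example is a geometric case of Mazur's problem on ranks in $p$-adic towers.

\begin{cor}[{=Corollary~\ref{cor: Lie}}]\label{main cor: Lie}
Let $A$ and $v$ be as in Theorem \ref{main thm: many moduli}. Let $K_\infty/K$ be a Galois extension unramified over $U$ whose group is a $p$-adic Lie group of dimension less than $\max\{v,\binom v2\}$. Then $A(K_\infty)$ has finite rank.
\end{cor}

\begin{cor}[{=Corollary~\ref{cor: PSL}}]\label{main cor: PSL}
Let $A$ be as in Theorem \ref{main thm: many moduli}, with $v\geq4$. For every sufficiently large prime power $q$, the rank of $A$ does not increase in any $\mathrm{PSL}_2(\FF_q)$-extension of $K$ unramified over $U$.
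\end{cor}

To prove Theorem \ref{main thm}, we restrict to a base of dimension $m$. To $r$ independent points on a cover of degree $n$ we attach a symmetric bilinear form $B$ on $(\RR^r)^{\otimes m}$, by integrating products of the Betti forms introduced by Mok \cite{Mok91}. The topology of the cover gives $\rank B=O(n)$, while the Hodge index theorem gives $\rank B\geq c\,r^m$.

Several ingredients have earlier forms. The Hodge index theorem is applied to the classes $\ii\,\alpha\wedge\overline\alpha$ of holomorphic $1$-forms in \cite[Lemma~3.2]{XYZ26}, where it yields a vanishing result. Our Lemma \ref{lem: Hodge index} is a version, on a complete K\"ahler manifold, of the reverse Khovanskii--Teissier inequality (see \cite{LX17}). The inner product used in Lemma \ref{lem: lower bound} is an analogue of Forster's isotropic position \cite{For02}. Proposition \ref{prop: nondegeneracy} extends to real linear combinations of sections an argument of Gao \cite{Gao20} on the rank of the Betti map, a problem studied by Andr\'e--Corvaja--Zannier \cite{ACZ20}.

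\section{Betti forms on finite covers}\label{section: Betti forms}

Let $\mathbb A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $3$ structure, and let $\fA\to\mathbb A_g$ be the universal family. Throughout this section $S$ is a smooth connected quasi-projective variety of dimension $m\geq1$ with a morphism to $\mathbb A_g$, and $\calA\to S$ is the induced abelian scheme. Let $Y\to S$ be a connected finite \'etale cover of degree $n$, and let $P_1,\dots,P_r$ be sections of $\calA_Y$. Every section of $\calA_Y$ has a \textbf{classifying map} $Y\to\fA$.

The polarization is a flat symplectic form $Q$ on $\HH$. The identification $\HH_y=\Lie\calA_y$ gives a complex structure $J$ on each fiber, and $(a,b)=Q(a,Jb)$ is the Hodge metric. Locally we write $\calA_y=\CC^g/(\ZZ^g+\tau(y)\ZZ^g)$ and choose holomorphic logarithms $z_i$ of the sections $P_i$. For $s\in V=\RR^r$, put
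\[
z_s=\sum_i s_iz_i=a_s+\tau b_s,
\]
where $a_s$ and $b_s$ are real analytic with values in $\RR^g$. The pair $(a_s,b_s)$ is a local smooth section of $\HH$, well defined up to a flat section. Its differential $\delta_s$ is therefore a closed $\HH$-valued $1$-form on $Y$, and it is linear in $s$. As a form with values in $\CC^g$ it equals $dz_s-(d\tau)b_s$. Hence $\delta_s\colon T_yY\to\Lie\calA_y$ is complex linear.

For $s,t\in V$, define
\[
\eta(s,t)=\tfrac12Q(\delta_s\wedge\delta_t),\qquad \eta(s)=\eta(s,s).
\]
These are closed real $(1,1)$-forms, symmetric and bilinear in $(s,t)$, and they satisfy
\begin{equation}\label{eqn: eta}
\eta(s,t)(\xi,\ii\,\xi)=\bigl(\delta_s(\xi),\delta_t(\xi)\bigr)\qquad(\xi\in TY).
\end{equation}
In particular $\eta(s)\geq0$. For $s\in\ZZ^r$, it is the Betti form of the section $\sum s_iP_i$. We prove two propositions about products of these forms. The first holds for arbitrary sections.

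\begin{prop}\label{prop: upper bound}
The following statements hold.
\begin{enumerate}
\item There is a complete K\"ahler metric $\omega$ of finite volume on $Y$ for which every $\delta_s$ is bounded.
\item The symmetric bilinear form on $V^{\otimes m}$ defined by
\[
B(s_1\otimes\cdots\otimes s_m,\ t_1\otimes\cdots\otimes t_m)=\int_Y\eta(s_1,t_1)\wedge\cdots\wedge\eta(s_m,t_m)
\]
has rank at most $C_0n$, where $C_0$ depends only on $\calA\to S$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth projective compactification $\overline S$ of $S$ with simple normal crossing boundary, such that $S\to\mathbb A_g$ extends to a morphism to a toroidal compactification. By \cite[Chapter~IV]{FC90}, $\calA$ extends to a semi-abelian scheme $\calG\to\overline S$ with the following local description. Each point of $\overline S$ has a polydisc neighborhood $\Delta$ in which the boundary is $w_1\cdots w_k=0$. Over $\Delta\cap S$ we have $\calA=\CC^g/(\ZZ^g+\tau\ZZ^g)$, the standard basis of $\CC^g$ is a frame of $\Lie\calG$ over $\Delta$, and
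\begin{equation}\label{eqn: period matrix}
\tau=\sum_{j=1}^k\frac{\log w_j}{2\pi\ii}M_j+(\text{holomorphic on }\Delta),\qquad \operatorname{Im}\tau\geq c\cdot\mathrm{Id},
\end{equation}
with integral matrices $M_j$ and a constant $c>0$. In this frame the Hodge metric is $(\operatorname{Im}\tau)^{-1}$. Let $\widehat Y$ be the normalization of $\overline S$ in $\CC(Y)$. Let $\overline Y\to\widehat Y$ be a projective resolution that is an isomorphism over $Y$ and has simple normal crossing boundary.

\smallskip
\emph{Step 1: the metric.} Let $\kappa$ be a Fubini--Study form on $\overline Y$, and let $\omega_{\mathrm P}\geq\kappa$ be a complete K\"ahler metric of Poincar\'e type on $Y$. With $e_1,\dots,e_r$ the standard basis of $V$, put
\[
\omega=\omega_{\mathrm P}+\sum_{i=1}^r\eta(e_i).
\]
This metric is complete, and each $\delta_s$ is bounded for it by \eqref{eqn: eta}. Up to a normalizing factor, $\int_Y\eta(e_i)\wedge\kappa^{m-1}$ is the N\'eron--Tate height of $P_i$ (see \cite{GV19}), so it is finite. Therefore $\int_Y\omega\wedge\kappa^{m-1}<\infty$. By the Skoda--El Mir theorem, $\omega$ extends to a closed positive current on $\overline Y$. On a compact K\"ahler manifold, non-pluripolar products of closed positive $(1,1)$-currents have finite mass \cite[Proposition~1.6]{BEGZ10}. Hence $\int_Y\omega^m<\infty$, which proves (1).

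\smallskip
\emph{Step 2: bounded local primitives.} Take $\Delta$ as above, and let $N$ be a connected component of the preimage of $\Delta\cap S$ in $Y$. Denote by $V_N\subseteq V$ the subspace of those $s$ for which $\delta_s$ is exact on $N$. The group $\pi_1(N)$ is free abelian of rank at most $m$, so
\begin{equation}\label{eqn: codimension}
\operatorname{codim}V_N\leq\dim H^1(N,\HH)\leq 2gm.
\end{equation}
We claim that for $s\in V_N$ the form $\delta_s$ has a primitive on $N$ whose Hodge norm is bounded over each compact subset of $\Delta$.

For $s\in\ZZ^r$, the class of $\delta_s$ is, up to sign, the image of $P=\sum s_iP_i$ under the connecting map of the exponential sequence
\[
0\longrightarrow\HH_\ZZ\longrightarrow\Lie\calA\longrightarrow\calA\longrightarrow0.
\]
So $V_N$ is spanned by integral vectors, and it is enough to prove the claim for these. After replacing $s$ by a multiple, we have $P=\exp\varphi$ for a single-valued holomorphic map $\varphi\colon N\to\CC^g$. Viewed as a section of $\HH$, the map $\varphi$ is a primitive of $\delta_s$.

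At the generic point of each boundary divisor of $\widehat Y$, the pullback of $\calG$ is the identity component of the N\'eron model \cite[\S7.4]{BLR90}. After taking a further multiple, $P$ thus extends to a section of $\calG$ outside a subset of codimension at least two in $\widehat Y$. Near a general boundary point we may write $P=\exp\varphi'$ with $\varphi'$ holomorphic across the boundary. Then $\varphi-\varphi'=a+\tau b$ with $a,b\in\ZZ^g$. This difference is single-valued, so its logarithmic term in \eqref{eqn: period matrix} vanishes, and it is holomorphic across the boundary as well. As $\widehat Y$ is normal, $\varphi$ extends holomorphically to the whole component of the preimage of $\Delta$ that contains $N$. This component is finite over $\Delta$, so $\varphi$ is bounded over compact subsets of $\Delta$. The lower bound for $\operatorname{Im}\tau$ now gives the claim.

\smallskip
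\emph{Step 3: modified forms.} Cover $\overline S$ by polydiscs $\Delta_1,\dots,\Delta_\nu$ as above, and fix a smooth partition of unity with $\Supp\rho_\alpha\subset\Delta_\alpha$ compact. For each component $N$ over $\Delta_\alpha\cap S$, choose a linear projection $p_N\colon V\to V_N$. By Step 2, we can choose a primitive of $\delta_{p_N(s)}$ on $N$ that is linear in $s$ and bounded over $\Supp\rho_\alpha$. As $N$ varies, these primitives define a section $\beta_{s,\alpha}$ of $\HH$ over the preimage of $\Delta_\alpha\cap S$. Put
\[
\beta_s=\sum_\alpha\rho_\alpha\beta_{s,\alpha},\qquad \gamma_s=\delta_s-d\beta_s.
\]
Since $\omega\geq\kappa$, the forms $d\rho_\alpha$ are bounded on $Y$. So $\beta_s$, $d\beta_s$ and $\gamma_s$ are all bounded.

Now choose a second cover of $\overline S$ by polydiscs $O_1,\dots,O_{\nu'}$, such that for all $\lambda$ and $\alpha$ the polydisc $O_\lambda$ is either contained in $\Delta_\alpha$ or disjoint from $\Supp\rho_\alpha$. Both covers are independent of $Y$. The connected components of the preimages of the sets $O_\lambda\cap S$ cover $Y$, and there are at most $\nu'n$ of them.

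Let $O$ be one of these components, lying over $O_\lambda$. For each $\alpha$ with $O_\lambda\subseteq\Delta_\alpha$, let $N_\alpha$ be the component over $\Delta_\alpha\cap S$ that contains $O$. If $s$ lies in every $V_{N_\alpha}$, then all the corresponding $\beta_{s,\alpha}$ are primitives of $\delta_s$ on $O$. If they also agree at one point of $O$, then they agree on all of $O$, and $\gamma_s|_O=0$. By \eqref{eqn: codimension}, these requirements amount to at most $R=2g\nu(m+1)$ linear conditions on $s$. Thus $s\mapsto\gamma_s|_O$ has rank at most $R$, and the linear map
\begin{equation}\label{eqn: tensor map}
V^{\otimes m}\longrightarrow C^\infty\bigl(Y,(T^*Y\otimes\HH)^{\otimes m}\bigr),\qquad s_1\otimes\cdots\otimes s_m\mapsto\gamma_{s_1}\otimes\cdots\otimes\gamma_{s_m}
\end{equation}
has rank at most $\nu'R^mn$.

\smallskip
\emph{Step 4: the rank of $B$.} We have
\[
Q(\delta_s\wedge\delta_t)-Q(\gamma_s\wedge\gamma_t)=d\bigl(Q(\beta_s,\delta_t)-Q(\gamma_s,\beta_t)\bigr).
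\]
So replacing each $\delta$ by $\gamma$ changes the integrand of $B$ by a form $d\psi$, where $\psi$ and $d\psi$ are bounded and hence integrable. Gaffney's theorem \cite{Gaf54} says that $\int d\psi=0$ for such a form on a complete manifold. Therefore the kernel of \eqref{eqn: tensor map} lies in the kernel of $B$, and (2) holds with $C_0=\nu'R^m$.
\end{proof}

For the second proposition we need two results of Gao. Let $\fA^{[r]}$ be the $r$-th fiber power of $\fA$ over $\mathbb A_g$. It is uniformized by $\CC^{gr}\times\fH_g$, where $\fH_g$ is the Siegel upper half space. An irreducible subvariety of $\fA^{[r]}$ or of $\mathbb A_g$ is \textbf{bi-algebraic} if the analytic components of its preimage in the uniformizing space are algebraic. The following theorem is \cite[Theorem~1.1]{Gao20} together with \cite[Proposition~1.1]{Gao17}, applied to $r$-th powers of abelian varieties.

\begin{thm}[Gao]\label{thm: Gao}
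Let $\widetilde\Phi$ be an irreducible analytic germ in $\CC^{gr}\times\fH_g$. Let $\Psi$ be the Zariski closure of its image in $\fA^{[r]}$, and let $T$ be the smallest bi-algebraic subvariety containing $\Psi$. Then
\[
\dim\widetilde\Phi^{\mathrm{Zar}}+\dim\Psi\geq\dim\widetilde\Phi+\dim T.
\]
The image $M$ of $T$ in $\mathbb A_g$ is bi-algebraic. After passing to a finite cover of $M$, the variety $T$ is the translate of an abelian subscheme by a torsion section and by a constant section of a constant abelian subscheme.
\end{thm}

\begin{prop}\label{prop: nondegeneracy}
Suppose that some point $y\in Y$ satisfies the following conditions.
\begin{enumerate}
\item The fiber $\calA_y$ is simple, and all its endomorphisms extend to $\calA_Y$.
\item For every nonzero $(f_1,\dots,f_r)\in\End(\calA_y)^r$, the section $\sum f_iP_i$ is nonzero at $y$, and its classifying map is an immersion at $y$.
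\end{enumerate}
Then $\eta(s_1)\wedge\cdots\wedge\eta(s_m)$ is not identically zero for any linearly independent $s_1,\dots,s_m\in V$.
\end{prop}

\begin{proof}
Let $W$ be a subset of $\{s_1,\dots,s_m\}$ with $k\geq1$ elements. We first show that $\sum_{s\in W}\eta(s)$ has rank at least $k$ at some point. Near $y$, consider the real analytic map $\beta_W=(a_s,b_s)_{s\in W}$. Its fiber through a point $y'$ is the zero set of the holomorphic map
\[
G_{y'}(x)=\bigl(z_s(x)-a_s(y')-\tau(x)b_s(y')\bigr)_{s\in W}.
\]
Let $\Phi$ be an irreducible component of the germ of $\{G_y=0\}$ at $y$. We claim that $\dim\Phi\leq m-k$.

We may assume $\dim\Phi>0$. Let $Z$ be the Zariski closure of $\Phi$ in $Y$. By (2), the map $(z_1,\dots,z_r,\tau)$ is an immersion at $y$. We apply Theorem \ref{thm: Gao} to the image $\widetilde\Phi$ of $\Phi$ under this map. Here $\dim\widetilde\Phi=\dim\Phi$, and $\Psi$ is the closure of the image of $Z$, so $\dim\Psi\leq m$.

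Suppose that $T$ is not the full preimage of $M$ in $\fA^{[r]}$. Then, over an irreducible finite cover $Z'$ of $Z$, the section $(P_1,\dots,P_r)$ is the sum of a section of a proper abelian subscheme $\calB\subset\calA^r_{Z'}$, a torsion section, and a constant section of a constant abelian subscheme $\calC$. By (1), there is a nonzero homomorphism $f=(f_i)\colon\calA_Y^r\to\calA_Y$ that kills the fiber of $\calB$ at a point over $y$. By rigidity it kills $\calB$. If $f$ also kills $\calC$, then $\sum f_iP_i$ is torsion at $y$, so a multiple of $f$ violates (2). Otherwise $f$ maps $\calC$ onto $\calA_{Z'}$, because $\calA_y$ is simple. In that case $\calA_{Z'}$ is constant and $\sum f_iP_i$ is a constant section of it. The classifying map of this section then contracts $Z$, which again violates (2). Hence $\dim T=\dim M+gr$.

The projection of $\widetilde\Phi$ to $\fH_g$ lies in an algebraic set of dimension $\dim M$. The equations $G_y=0$ are algebraic in $(z_1,\dots,z_r,\tau)$, and for each $\tau$ they impose $gk$ independent affine conditions on $(z_1,\dots,z_r)$. So $\dim\widetilde\Phi^{\mathrm{Zar}}\leq\dim M+g(r-k)$. Theorem \ref{thm: Gao} now gives $\dim\Phi\leq m-gk$, which proves the claim.

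By the claim, there is a small closed ball $D$ of complex dimension $k$, centered at $y$, on which $G_y$ vanishes only at $y$. For $y'\in D$ close to $y$, the map $G_{y'}$ has no zero on $\partial D$, so its zero set in $D$ is finite. Thus $\beta_W|_D$ has finite fibers near $y$. By the constant rank theorem it is an immersion at some point. At that point $\sum_{s\in W}\eta(s)$ is positive definite on $TD$ by \eqref{eqn: eta}. Since this form is real analytic, it has rank at least $k$ on a dense open subset of $Y$.

Finally, choose a point $x$ at which this holds for every $W$. Let $E_j\subseteq T_x^{*1,0}Y$ be the span of the coordinates of $\delta_{s_j}$. Any $k$ of the spaces $E_j$ span a space of dimension at least $k$. By Rado's theorem on independent transversals, there are linearly independent covectors $\ell_j\in E_j$. We have $\eta(s_j)\geq\varepsilon\ii\,\ell_j\wedge\overline{\ell_j}$ at $x$ for some $\varepsilon>0$, so the product of the forms $\eta(s_j)$ is positive at $x$.
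\end{proof}

\section{Proof of Theorem \ref{main thm}}\label{section: proof}

We continue with the setting of \S\ref{section: Betti forms}, and fix a metric $\omega$ as in Proposition \ref{prop: upper bound}. What remains is a lower bound for the rank of $B$. It rests on the following consequence of the Hodge index theorem. Since $Y$ need not be compact, we include a proof of the index theorem in the form that we use.

\begin{lem}\label{lem: Hodge index}
Let $\Theta,\alpha_1,\dots,\alpha_m$ be smooth, closed, bounded, semipositive $(1,1)$-forms on $(Y,\omega)$. Then
\[
\Bigl(\int_Y\Theta^m\Bigr)^{m-1}\int_Y\alpha_1\wedge\cdots\wedge\alpha_m\leq2^{\binom m2}\prod_{j=1}^m\int_Y\alpha_j\wedge\Theta^{m-1}.
\]
\end{lem}

\begin{proof}
We may assume $m\geq2$. By adding $\varepsilon\omega$ to each form and letting $\varepsilon\to0$, we may also assume that all the forms are uniformly comparable with $\omega$. Let $\Omega$ be a product of $m-2$ of them, with repetitions allowed. On bounded closed real $(1,1)$-forms, consider the pairing
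\[
q(\alpha,\alpha')=\int_Y\alpha\wedge\alpha'\wedge\Omega.
\]
We claim that $q(\alpha,\Theta)=0$ implies $q(\alpha,\alpha)\leq0$.

Let $\sigma$ be the finite measure $\Theta^2\wedge\Omega$. For a real $(1,1)$-form $\gamma$, define a function $\Lambda\gamma$ by $\gamma\wedge\Theta\wedge\Omega=(\Lambda\gamma)\sigma$. Alexandrov's inequality for mixed discriminants gives, at every point,
\begin{equation}\label{eqn: Alexandrov}
\gamma^2\wedge\Omega\leq(\Lambda\gamma)^2\sigma.
\end{equation}
The operator $Lu=\Lambda(\ii\,\partial\overline\partial u)$ is uniformly elliptic. It is symmetric with respect to $\sigma$, because $\Theta\wedge\Omega$ is closed. If $f\in L^2(\sigma)$ is orthogonal to $L(C_c^\infty(Y))$, then $f$ is smooth and $Lf=0$. Integrating by parts against $\chi^2f$ gives
\[
\int_Y\chi^2|df|^2\sigma\leq C\int_Yf^2|d\chi|^2\sigma\qquad(\chi\in C_c^\infty(Y)).
\]
By completeness we can let $\chi\to1$ with $\sup|d\chi|\to0$, so $f$ is constant. Hence $L(C_c^\infty(Y))$ is dense in the space of $L^2$ functions of mean zero.

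If $q(\alpha,\Theta)=0$, then $\Lambda\alpha$ has mean zero. So there are $u_j\in C_c^\infty(Y)$ with $\Lambda\alpha+Lu_j\to0$ in $L^2(\sigma)$. By Stokes' theorem and \eqref{eqn: Alexandrov},
\[
q(\alpha,\alpha)=\int_Y(\alpha+\ii\,\partial\overline\partial u_j)^2\wedge\Omega\leq\|\Lambda\alpha+Lu_j\|_{L^2(\sigma)}^2\longrightarrow0.
\]
This proves the claim.

Now let $\alpha$ and $\alpha'$ be semipositive. Write $\alpha=a\Theta+\alpha_0$ and $\alpha'=a'\Theta+\alpha_0'$, where $\alpha_0$ and $\alpha_0'$ are $q$-orthogonal to $\Theta$. Then $a,a'\geq0$. From $q(\alpha,\alpha)\geq0$ we get $-q(\alpha_0,\alpha_0)\leq a^2q(\Theta,\Theta)$, and similarly for $\alpha'$. The Cauchy--Schwarz inequality for $-q$ on $\Theta^\perp$ gives $q(\alpha_0,\alpha_0')\leq aa'q(\Theta,\Theta)$. Therefore
\begin{equation}\label{eqn: two forms}
q(\alpha,\alpha')\,q(\Theta,\Theta)\leq2\,q(\alpha,\Theta)\,q(\alpha',\Theta).
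\end{equation}

For $I\subseteq\{1,\dots,m\}$, put $\phi(I)=\int_Y\Theta^{m-|I|}\wedge\bigwedge_{j\in I}\alpha_j>0$. For distinct $i,j\notin I$, inequality \eqref{eqn: two forms} reads
\[
\frac{\phi(I\cup\{i,j\})}{\phi(I\cup\{i\})}\leq2\,\frac{\phi(I\cup\{j\})}{\phi(I)}.
\]
Applying it $j-1$ times, we get
\[
\frac{\phi(\{1,\dots,j\})}{\phi(\{1,\dots,j-1\})}\leq2^{j-1}\frac{\phi(\{j\})}{\phi(\emptyset)}.
\]
The product of these inequalities over $j=1,\dots,m$ is the assertion.
\end{proof}

\begin{lem}\label{lem: lower bound}
Suppose that $r>m$, and that $\eta(s_1)\wedge\cdots\wedge\eta(s_m)$ is not identically zero for any linearly independent $s_1,\dots,s_m\in V$. Then
\[
\rank B\geq2^{-\binom m2}(2gm)^{-2m}\,r^m.
\]
\end{lem}

\begin{proof}
We begin by choosing an inner product on $V$. For a positive definite symmetric $r\times r$ matrix $h$ of determinant one, put
\[
\mathcal I(h)=\int_Y\Bigl(\sum_{i,j}h_{ij}\,\eta(e_i,e_j)\Bigr)^m.
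\]
By the hypothesis and compactness, $\int_Y\eta(u_1)\wedge\cdots\wedge\eta(u_m)$ is at least some $c>0$ for all orthonormal $u_1,\dots,u_m\in\RR^r$. Let $h_1\geq\cdots\geq h_r$ be the eigenvalues of $h$. Diagonalizing $h$, we obtain
\[
\mathcal I(h)\geq c\,h_1\cdots h_m\geq c\,h_1(h_2\cdots h_r)^{\frac{m-1}{r-1}}=c\,h_1^{\frac{r-m}{r-1}}.
\]
So $\mathcal I$ is proper and attains a positive minimum $\mathcal I_0$. After a change of basis of $V$, the minimum is attained at the identity matrix. We denote the new basis again by $e_1,\dots,e_r$, declare it orthonormal, and put
\[
\Theta=\sum_i\eta(e_i),\qquad\text{so that}\qquad\int_Y\Theta^m=\mathcal I_0.
\]
The form $\Theta$ is the same for every orthonormal basis. The derivative of $\mathcal I$ at the identity vanishes in all traceless symmetric directions. Hence the matrix with entries $\int_Y\eta(e_i,e_j)\wedge\Theta^{m-1}$ is scalar. Its trace is $\mathcal I_0$, so
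\[
\int_Y\eta(s)\wedge\Theta^{m-1}=\frac{\mathcal I_0}{r}\,|s|^2\qquad(s\in V).
\]

Put $b=2^{\binom m2}\mathcal I_0/r^m$. Lemma \ref{lem: Hodge index} now gives
\[
0\leq\int_Y\eta(s_1)\wedge\cdots\wedge\eta(s_m)\leq b\,|s_1|^2\cdots|s_m|^2.
\]
For unit vectors $s$ and $t$, we have $\eta(s,t)=\eta(\frac{s+t}2)-\eta(\frac{s-t}2)$ and $|\frac{s+t}2|^2+|\frac{s-t}2|^2=1$. Given any orthonormal basis and multi-indices $I=(i_1,\dots,i_m)$, $I'=(i_1',\dots,i_m')$, write
\[
\eta_{II'}=\eta(e_{i_1},e_{i_1'})\wedge\cdots\wedge\eta(e_{i_m},e_{i_m'}),\qquad B_{II'}=\int_Y\eta_{II'}.
\]
Expanding each factor as a difference of two semipositive forms, we find
\begin{equation}\label{eqn: entries}
|B_{II'}|\leq b,\qquad|\eta_{II'}|\leq\Theta^m.
\end{equation}
The second inequality holds pointwise, because the two semipositive forms in the expansion of $\eta(e_i,e_{i'})$ have sum $\frac12(\eta(e_i)+\eta(e_{i'}))\leq\Theta$.

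We view $B$ as a symmetric operator on $V^{\otimes m}$. Then $\tr B=\mathcal I_0$, and
\[
\tr B^2=\int_Y\sum_{I,I'}B_{II'}\,\eta_{II'}.
\]
The integrand is the inner product of two tensors, so at each point $x\in Y$ we may compute it in any orthonormal basis. The map $s\mapsto\delta_s(x)$ takes values in $\operatorname{Hom}_\CC(T_xY,\Lie\calA_x)$, which has real dimension $2gm$. So we can choose an orthonormal basis in which at most $2gm$ vectors lie outside the kernel of this map. Then at most $(2gm)^{2m}$ terms of the sum are nonzero at $x$. By \eqref{eqn: entries}, the integrand is at most $(2gm)^{2m}b\,\Theta^m$. Therefore
\[
\rank B\geq\frac{(\tr B)^2}{\tr B^2}\geq\frac{\mathcal I_0}{(2gm)^{2m}\,b},
\]
which is the stated bound.
\end{proof}

We can now compare the two bounds.

\begin{proof}[Proof of Theorem \ref{main thm}]
Torsion points, homomorphisms and polarizations of abelian varieties do not change under extension of an algebraically closed ground field. It follows that $A_{<m}$ is divisible, is stable under $\End(A_{\Kbar})$, and is compatible with isogenies. Hence $A(\Kbar)/A_{<m}$ is a vector space over the division algebra $E=\End(A_{\Kbar})\otimes\QQ$, and $\dim_\QQ E\leq2g$.

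We are free to shrink $U$ and to replace $A$ by an isogenous abelian variety. We may also replace $K$ by a fixed finite extension $K'$, and each $F$ by $FK'$. So we may assume that $\calA\to U$ is induced by a morphism $U\to\mathbb A_g$, and that all endomorphisms of $A_{\Kbar}$ extend to $\calA$. Every $P\in A(F)$ extends to a section over $U_F$, and $\mu(A,P)$ is the dimension of the image of its classifying map $U_F\to\fA$. If $\dim U<m$, then $A_{<m}=A(\Kbar)$ and there is nothing to prove. So assume $\dim U\geq m$.

For each $F$, let $\rho_F$ be the rank to be estimated. It is finite by the Lang--N\'eron theorem. Choose $P_1,\dots,P_r\in A(F)$, with $r=r_F$, whose classes form a basis of the $E$-span of $A(F)$ in $A(\Kbar)/A_{<m}$. Then $\rho_F\leq2g\,r_F$. For every nonzero $f=(f_i)\in\End(A)^r$, the point $P_f=\sum f_iP_i$ lies outside $A_{<m}$. So $P_f\neq0$, and its classifying map has generic rank at least $m$.

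Since $\pi_1(U)$ is finitely generated, there are only countably many pairs $(F,f)$. A very general point $u\in U$ therefore has the following two properties. First, $\End(\calA_u)=\End(A)$, so that $\calA_u$ is simple. Second, for every $(F,f)$ and every $y\in U_F$ over $u$, we have $P_f(y)\neq0$, and the differential at $y$ of the classifying map of $P_f$ has rank at least $m$.

The kernels of these differentials form a countable family of subspaces of $T_uU$, each of codimension at least $m$. Choose a smooth connected locally closed subvariety $S\subseteq U$ of dimension $m$ through $u$ such that $T_uS$ meets each of them only in zero. The same $S$ serves for all $F$.

Given $F$, let $Y$ be a connected component of the preimage of $S$ in $U_F$. It is a finite \'etale cover of $S$ of degree at most $[F:K]$. Any point $y\in Y$ over $u$ satisfies the conditions of Proposition \ref{prop: nondegeneracy}. If $r_F>m$, then Lemma \ref{lem: lower bound} and Proposition \ref{prop: upper bound} give
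\[
2^{-\binom m2}(2gm)^{-2m}\,r_F^m\leq\rank B\leq C_0\,[F:K].
\]
In all cases, therefore,
\[
\rho_F\leq2g\cdot\max\Bigl\{m,\ 2^{\frac{m-1}2}(2gm)^2\bigl(C_0[F:K]\bigr)^{1/m}\Bigr\},
\]
where $C_0$ does not depend on $F$.
\end{proof}

\section{Applications}\label{section: applications}

We return to the notation of \S\ref{section: introduction} and deduce the remaining results stated there. We first treat Question \ref{ques: sublinear}, and then Galois extensions with prescribed groups.

\begin{thm}[=Theorem \ref{main thm: many moduli}]\label{thm: many moduli}
Suppose that every simple factor of $A_{\Kbar}$ has at least $v\geq1$ moduli. Then $\rank A(F)=O([F:K]^{1/v})$ for the finite extensions $F$ unramified over $U$.
\end{thm}

\begin{proof}
After a fixed finite extension of $K$ and an isogeny, $A$ is a product of geometrically simple abelian varieties. So we may assume that $A$ is geometrically simple. Every point $P$ satisfies $\mu(A,P)\geq\mu(A)\geq v$, so $A_{<v}$ is the torsion subgroup. Now apply Theorem \ref{main thm} with $m=v$.
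\end{proof}

For example, let $U$ be the configuration space of $2g+2$ distinct points $t_i\in\CC$, and let $A$ be the Jacobian of the curve $y^2=\prod_i(x-t_i)$. It is geometrically simple and has $2g-1$ moduli. The connected finite \'etale covers of $U$ correspond to the subgroups of finite index in the pure braid group. Over the cover attached to any subgroup of index $n$, congruence or not, the rank of $A$ is $O(n^{1/(2g-1)})$.

\begin{thm}[=Theorem \ref{main thm: one modulus}]\label{thm: one modulus}
Suppose that $A$ is geometrically simple with $\mu(A)=1$. Let $A_0$ be a model of $A_{\Kbar}$ over an algebraically closed field $K_0\subseteq\Kbar$ of transcendence degree one over $\CC$. Then
\[
\rank A(F)=\rank\bigl(A(F)\cap A_0(K_0)\bigr)+O\bigl([F:K]^{1/2}\bigr)
\]
for the finite extensions $F$ unramified over $U$.
\end{thm}

\begin{proof}
Every algebraically closed field of definition of $A_{\Kbar}$ contains the coordinates of its moduli point, and hence contains $K_0$. Any two models over $K_0$ determine the same subgroup of $A(\Kbar)$, since an isomorphism between them over $\Kbar$ is already defined over $K_0$. So $A_{<2}=A_0(K_0)$, and we apply Theorem \ref{main thm} with $m=2$.
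\end{proof}

If $F/K$ is Galois, then $A(F)\otimes\QQ$ is a representation of the Galois group. Lower bounds for the dimensions of such representations can contradict Theorem \ref{thm: many moduli}.

\begin{cor}[=Corollary \ref{main cor: Lie}]\label{cor: Lie}
Let $A$ and $v$ be as in Theorem \ref{thm: many moduli}. Let $K_\infty/K$ be a Galois extension unramified over $U$ whose group $G$ is a $p$-adic Lie group of dimension $d<\max\{v,\binom v2\}$. Then $A(K_\infty)$ has finite rank.
\end{cor}

\begin{proof}
After replacing $K$ by a finite subextension, we may assume that $G$ is a uniform pro-$p$ group. We use the following facts from \cite[Chapters~4 and~8]{DDMS99}. The $p^k$-th powers form an open normal subgroup $G_k$ of index $p^{dk}$, these subgroups have trivial intersection, and $[G_a,G_b]\subseteq G_{a+b}$. Let $K_k$ be the fixed field of $G_k$. By Theorem \ref{thm: many moduli},
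\begin{equation}\label{eqn: tower}
\rank A(K_k)=O(p^{dk/v}).
\end{equation}
Suppose that $k\geq2$ and $\rank A(K_k)>\rank A(K_{k-1})$. Then $G_{k-1}$ acts nontrivially on $A(K_k)\otimes\QQ$. It is enough to show that $k$ is bounded.

Some element of $G$ acts on $A(K_k)\otimes\QQ$ with order exactly $p^k$. So $\rank A(K_k)\geq(p-1)p^{k-1}$. If $d<v$, this bounds $k$ by \eqref{eqn: tower}.

Now suppose $d<\binom v2$. Let $\pi$ be an irreducible constituent of $A(K_k)\otimes\CC$ on which $G_{k-1}$ acts nontrivially, and put $a=\lceil k/2\rceil$. The normal subgroup $G_a/G_k$ of $G/G_k$ is abelian. Its characters that occur in $\pi$ are conjugate to each other and nontrivial on $G_{k-1}$, so they have order $p^{k-a}$. By Clifford theory and the monomiality of finite $p$-groups, $\pi$ is induced from a character $\chi$ of a subgroup $H\supseteq G_a$. The order of $\chi$ is $p^j$ with $j\geq k-a=\lfloor k/2\rfloor$.

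Let $F$ be the fixed field of $\ker\chi$, so that $[F:K]=p^j\dim\pi$. The space $A(F)\otimes\QQ$ is a rational representation of $H/\ker\chi$ whose complexification contains $\chi$. So its dimension is at least $(p-1)p^{j-1}$. Theorem \ref{thm: many moduli}, applied to $F$, gives $p^{j(v-1)}=O(\dim\pi)$. On the other hand, $\dim\pi=O(p^{dk/v})$ by \eqref{eqn: tower}. Since $d/v<(v-1)/2$, these two estimates bound $k$.
\end{proof}

\begin{cor}[=Corollary \ref{main cor: PSL}]\label{cor: PSL}
Let $A$ be as in Theorem \ref{thm: many moduli}, with $v\geq4$. If $q$ is a sufficiently large prime power, then $\rank A(F)=\rank A(K)$ for every Galois extension $F/K$ unramified over $U$ with group $\mathrm{PSL}_2(\FF_q)$.
\end{cor}

\begin{proof}
For $q\geq5$, every nontrivial complex representation of $\mathrm{PSL}_2(\FF_q)$ has dimension at least $(q-1)/2$. If the rank increases, then Theorem \ref{thm: many moduli} gives $(q-1)/2=O(q^{3/4})$, which bounds $q$.
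\end{proof}

\end{document}
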